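\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\ko}{\Bbbk}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\capp}{\mathrm{cap}}
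\newcommand{\cupp}{\mathrm{cup}}

\begin{document}

\begin{center}
{\bf\Large Fusion categories that do not lift to characteristic zero}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 2.5em

\noindent{\sc Abstract}\\[3pt]
We construct a spherical fusion category of rank 16 in characteristic five that has no lift to characteristic zero. This answers the lifting question of Etingof, Nikshych and Ostrik in the negative. The obstruction depends on the fusion rules alone: over any commutative ring, the pentagon equations for the $6j$-symbols of these fusion rules imply $5=0$. In particular, there is a fusion ring that can be categorified in characteristic five and in no other characteristic. The example is the first member of an infinite family. It is obtained by reducing the even part of the $E_8$ fusion category modulo five and gluing several copies along their common Fibonacci subcategory.

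\tableofcontents

\section{Introduction}

A fusion category is determined by its fusion rules together with finitely many numbers, the $6j$-symbols. These are the matrix elements of the associativity constraint with respect to bases of the spaces $\Hom(i\otimes j,k)$, for simple objects $i,j,k$. They are subject to the pentagon equations and to a few invertibility conditions. All these conditions have integer coefficients, so that for a given fusion ring one can look for solutions in any field, or indeed in any commutative ring. Fuchs and Gr\o sfjeld \cite{FG} set up the notion of a category with $6j$-symbols in this generality, before specializing to characteristic zero in their study of tetrahedral symmetry.

One would like to know whether any fusion rules are lost by this specialization. Etingof, Nikshych and Ostrik proved that a fusion category in characteristic $p$ whose global dimension is non-zero has a unique lift to the ring of Witt vectors \cite[Thm.\,9.3]{ENO}. This extends the theorem of Etingof and Gelaki on semisimple cosemisimple Hopf algebras \cite{EG1}, and the lifting is faithful \cite{Et}. Whether \emph{every} fusion category in positive characteristic lifts to characteristic zero is a question that goes back to \cite[Sect.\,9]{ENO}; see also \cite[Sect.\,9.16]{EGNO}.

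The familiar categories of global dimension zero give no reason to doubt it. The category of vector spaces graded by $\mathbb Z/p$ obviously lifts. The Verlinde category $\mathrm{Ver}_p$ (see \cite{Os}) lifts to a quantum group category once a $p$th root of unity is adjoined. Reductions of quantum group categories and of group-theoretical categories have been studied in \cite{EG2}, and these lift by construction. We know of no earlier example of a fusion category without a lift. The aim of this paper is to supply one.

\medskip

Our result concerns the commutative fusion rings
\begin{equation}\label{eq:Kn}
K_n:=\mathbb Z[\tau,x_1,\dots,x_n]\,\big/\,\big(\tau^2=1+\tau,\ \ x_i^2=1+x_i+\tau x_i\big),
\qquad n\ge1,
\end{equation}
which have rank $2^{n+1}$. We show in Theorem \ref{thm:main} that \emph{$K_n$ is the Grothendieck ring of a fusion category over an algebraically closed field $\ko$ if and only if $n\le2$ or $\ko$ has characteristic five}. Moreover, for $n\ge3$ a categorification of $K_n$ over a commutative ring can exist only if $5=0$ in that ring. The categories in characteristic five therefore do not lift to any ring of characteristic zero, however ramified, nor even to Witt vectors of length two (Corollary \ref{cor:nolift}). They are defined over the field with 25 elements and are spherical (Proposition \ref{prop:spherical}).

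The reason for the obstruction is simple. A categorification of $K_n$ contains $n$ subcategories of rank four, any two of which meet in a Fibonacci category $\F$. Each of them induces a braiding on $\F$, and the braidings induced by two different ones are reverse to each other (Proposition \ref{prop:commute}). If there are three, then $\F$ must be symmetric, and a Fibonacci category is symmetric only when $5=0$.

For the existence part we start from the fusion category with fusion graph $E_8$, whose even part categorifies $K_1$ and contains $\F$ as a central subcategory. We prove that this category, together with its central structure, can be reduced modulo every prime (Proposition \ref{prop:E}). Modulo five the braiding of $\F$ becomes symmetric, and then any number of copies can be glued along $\F$.

Several of our tools are due to others. The gluing of \emph{two} copies of $E_8$ over the complex numbers is known from Ocneanu's algebra of quantum symmetries \cite{Oc}, and tensor products over a braided category are treated in general in \cite{Gr}. The symmetric Fibonacci category in characteristic five is the even part of $\mathrm{Ver}_5$ \cite{Os}. Our proof of integrality adapts Bigelow's evaluation algorithm for the $E_8$ planar algebra \cite{Bi}, an instance of the jellyfish method \cite{BMPS}. What we add to that algorithm is a choice of generator for which no denominators occur.

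Our examples exist only in characteristic five. We do not decide whether there are fusion categories without a lift in the other positive characteristics.

\medskip

The paper is arranged as follows. Section \ref{sec:prel} fixes the setting. In Section \ref{sec:half} we derive the obstruction, by showing that certain half-braidings exist and are unique. Section \ref{sec:five} contains the construction and the main theorem. The diagrammatic argument on which the integrality statement rests is given in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prel}

Let $R$ be a non-zero commutative ring, and let $K$ be a fusion ring with basis $S$ and structure constants $N_{ij}^k$.

\begin{defi}\label{def:cat}
A \emph{categorification of $K$ over $R$} is an additive $R$-linear rigid monoidal category with objects labeled by the elements $i\in S$, called the \emph{simple} objects, such that:
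\begin{itemize}\itemsep0pt
\item[(i)] the monoidal unit is the object $1\in S$;
\item[(ii)] $\End(i)$ is free of rank one on $\id_i$, and $\Hom(i,j)=0$ for $i\ne j$;
\item[(iii)] every object is isomorphic to a finite direct sum of simple objects;
\item[(iv)] $i\otimes j\cong\bigoplus_{k\in S}k^{\oplus N_{ij}^k}$.
\end{itemize}
\end{defi}

Up to equivalence these are the veined fusion categories of \cite[Sect.\,2]{FG}, taken over $R$. In the notation used there, a categorification amounts to invertible matrices $\mathrm F^{(i\,j\,k)\,l}$ over $R$ that satisfy the pentagon equations and the unit normalization, and for which the entries $\mathrm F^{(i\,\bar\imath\,i)\,i}_{1,1}$ are invertible. Over an algebraically closed field a categorification of $K$ is the same as a fusion category with Grothendieck ring $K$. We suppress associators and unit constraints throughout.

A ring homomorphism $R\to R'$ turns a categorification over $R$ into one over $R'$, by extension of scalars in all morphism spaces. A \emph{lift} of a fusion category $\C$ over $\ko$ is a categorification over a ring $R$, together with a homomorphism $R\to\ko$ that turns it into a category equivalent to $\C$. It is a \emph{lift to characteristic zero} if $R$ contains $\mathbb Z$.

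\begin{defi}
Let $\D$ be a monoidal category and $\C\subseteq\D$ a full monoidal subcategory.
\\[2pt]
(i) A \emph{half-braiding with $\C$} on an object $W\in\D$ is a natural family of isomorphisms $e_U\colon W\otimes U\to U\otimes W$, for $U\in\C$, such that $e_{U\otimes V}=\widehat e_{U,V}$. Here we abbreviate
\begin{equation}
\widehat e_{U,V}:=(\id_U\otimes e_V)\circ(e_U\otimes\id_V).
\end{equation}
(ii) A \emph{central structure} on $\C$ is a monoidal functor from $\C$ to the Drinfeld center $\ZZ(\D)$ that lifts the inclusion.
\end{defi}

A central structure endows $\C$ with a braiding. For a braided category $\C$ we denote by $\C^\rev$ the same category with the reverse braiding.

By a \emph{Fibonacci category} we mean a categorification of $\mathbb Z[\tau]/(\tau^2=1+\tau)$. The prime five enters through the following observation, which over a field is well known.

\begin{lem}\label{lem:five}
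If a Fibonacci category over $R$ has a symmetric braiding, then $5=0$ in $R$.
\end{lem}

\begin{proof}
A rigid symmetric category has a canonical trace, which is additive and multiplicative. Hence the dimension $d$ of $\tau$ obeys $d^2=1+d$. The self-braiding of $\tau$ acts on the summands $1$ and $\tau$ of $\tau\otimes\tau$ by scalars $r$ and $s$ with $r^2=s^2=1$. The trace of the self-braiding of any object is the dimension of that object, so $d=r+sd$, that is,
\begin{equation}
(1-s)\,d=r .
\end{equation}
Thus $1-s$ is invertible, and $(1-s)(1+s)=0$ gives $s=-1$ and $2d=r$. It follows that $1=4d^2=4+2r$. Squaring $2r=-3$ yields $4=9$.
\end{proof}

We finally fix notation for the rings \eqref{eq:Kn}. The basis of $K_n$ consists of the elements $x_I$ and $\tau x_I$, where $I\subseteq\{1,\dots,n\}$ and $x_I:=\prod_{i\in I}x_i$. The structure constants are non-negative. The coefficient of $1$ in the product of two basis elements is $1$ if they are equal and $0$ otherwise. So $K_n$ is a fusion ring in which every basis element is self-dual.

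\section{Half-braidings in categorifications of \texorpdfstring{$K_n$}{Kn}}\label{sec:half}

In this section $\D$ is a categorification of $K_n$ over $R$, with $n\ge2$. We write $X_i$ and $Y_i$ for the simple objects labeled by $x_i$ and $\tau x_i$. Let $\D_i$ be the full monoidal subcategory with simple objects $1,\tau,X_i,Y_i$, and let $\F$ be the Fibonacci subcategory with simple objects $1,\tau$.

Fix two different indices $i$ and $j$. We will use two consequences of the fusion rules:
\begin{itemize}\itemsep0pt
\item[(a)] Every simple object of $\D_i$ is a direct summand of a tensor power of $X_i$.
\item[(b)] As $w$ runs through the simple objects of $\D_j$, the objects $w\otimes X_i\cong X_i\otimes w$ are simple and pairwise non-isomorphic.
\end{itemize}
By (b) with $i$ and $j$ exchanged, the functors $X_j\otimes-$ and $-\otimes X_j$ from $\D_i$ to $\D$ are fully faithful and isomorphic to each other.

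\subsection{Uniqueness}

\begin{lem}\label{lem:unique}
Let $e$ and $e'$ be half-braidings with $\D_i$ on objects $W$ and $W'$ of $\D_j$. Then every morphism $g\colon W\to W'$ satisfies
\begin{equation}\label{eq:intertwine}
e'_U\circ(g\otimes\id_U)=(\id_U\otimes g)\circ e_U\qquad\text{for all }U\in\D_i .
\end{equation}
In particular, an object of $\D_j$ has at most one half-braiding with $\D_i$.
\end{lem}

\begin{proof}
The class of objects $U$ for which \eqref{eq:intertwine} holds is closed under tensor products, direct sums and direct summands. By (a) it is therefore enough to consider $U=X_i$.

Choose morphisms $\iota\colon X_i\to X_i\otimes X_i$ and $\pi\colon X_i\otimes X_i\to X_i$ with $\pi\circ\iota=\id$. For each simple $w\in\D_j$ choose an isomorphism $\gamma_w\colon w\otimes X_i\to X_i\otimes w$. By (b) there is a scalar $\alpha_w\in R$ such that
\begin{equation}
(\pi\otimes\id_w)\circ(\id_{X_i}\otimes\gamma_w)\circ(\gamma_w\otimes\id_{X_i})\circ(\id_w\otimes\iota)=\alpha_w\,\gamma_w .
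\end{equation}
Decompose $W=\bigoplus_w w^{\oplus m_w}$. Again by (b), we have $e_{X_i}=\bigoplus_w M_w\,\gamma_w$ with invertible $m_w\times m_w$-matrices $M_w$ over $R$. Naturality of $e$ gives
\begin{equation}
e_{X_i}=(\pi\otimes\id_W)\circ\widehat e_{X_i,X_i}\circ(\id_W\otimes\iota),
\end{equation}
which says that $M_w=\alpha_wM_w^2$. So whenever $m_w>0$, the scalar $\alpha_w$ is invertible and $M_w$ is $\alpha_w^{-1}$ times the unit matrix. The same holds for $e'$, and \eqref{eq:intertwine} for $U=X_i$ follows.
\end{proof}

\subsection{Existence}

Let $J$ be a natural family of automorphisms $J_{U,V}$ of $U\otimes V$, for $U,V\in\D_i$. By a \emph{$J$-twisted half-braiding} on $W\in\D$ we mean a natural family of isomorphisms $e_U\colon W\otimes U\to U\otimes W$, for $U\in\D_i$, such that
\begin{equation}\label{eq:twisted}
e_{U\otimes V}=(J_{U,V}\otimes\id_W)\circ\widehat e_{U,V}.
\end{equation}

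\begin{lem}\label{lem:exist}
The object $X_j$ has a half-braiding with $\D_i$.
\end{lem}

\begin{proof}
Choose any natural isomorphism $e_U\colon X_j\otimes U\to U\otimes X_j$. Since $-\otimes X_j$ is fully faithful on $\D_i$, there is a unique natural family $J$ for which $e$ is a $J$-twisted half-braiding. We show that $J$ can be removed by rescaling $e$.

On $X_j\otimes X_j$ consider the isomorphisms
\begin{equation}
e^{(2)}_U:=(e_U\otimes\id_{X_j})\circ(\id_{X_j}\otimes e_U).
\end{equation}
Insert \eqref{eq:twisted} twice into $e^{(2)}_{U\otimes V}$, and move the inner factor $J_{U,V}$ through $e_{U\otimes V}$ by naturality. This shows that $e^{(2)}$ is a $J^2$-twisted half-braiding.

Let $\varepsilon$ be the idempotent that projects $X_j\otimes X_j\cong1\oplus X_j\oplus Y_j$ onto $X_j$. By (b), the equality
\begin{equation}
e^{(2)}_U\circ(\varepsilon\otimes\id_U)=(\id_U\otimes\varepsilon)\circ e^{(2)}_U
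\end{equation}
holds for $U=X_i$. It passes to tensor products, because $J^2_{U,V}\otimes\id$ commutes with $\id\otimes\varepsilon$. It passes to direct sums and summands by naturality. By (a) it thus holds for all $U\in\D_i$. Hence $e^{(2)}$ restricts to a $J^2$-twisted half-braiding $e'$ on $X_j$.

Using full faithfulness again, write $e'_U=(\lambda_U\otimes\id_{X_j})\circ e_U$ with a natural automorphism $\lambda$ of the identity functor of $\D_i$. Comparing \eqref{eq:twisted} for $e$ and for $e'$ we obtain
\begin{equation}
\lambda_{U\otimes V}\circ J_{U,V}=J_{U,V}^2\circ(\lambda_U\otimes\lambda_V).
\end{equation}
As $\lambda_{U\otimes V}$ commutes with every endomorphism of $U\otimes V$, this means $\lambda_{U\otimes V}=J_{U,V}\circ(\lambda_U\otimes\lambda_V)$. It follows that the isomorphisms $(\lambda_U^{-1}\otimes\id_{X_j})\circ e_U$ form an untwisted half-braiding.
\end{proof}

\subsection{The induced braidings on the Fibonacci subcategory}

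\begin{prop}\label{prop:commute}
(i) For $i\ne j$, every object $W\in\D_j$ has a unique half-braiding $c^{ji}_{W,-}$ with $\D_i$. The isomorphisms $c^{ji}_{W,U}$ are natural in both arguments and satisfy both hexagon identities, and
\begin{equation}\label{eq:inverse}
c^{ij}_{U,W}=\big(c^{ji}_{W,U}\big)^{-1}\qquad\text{for }U\in\D_i,\ W\in\D_j .
\end{equation}
(ii) The restriction of $c^{ji}$ to $\F\times\F$ is a braiding $b^i$ of $\F$ that does not depend on $j$. For $i\ne j$ the braiding $b^j$ is the reverse of $b^i$.
\end{prop}

\begin{proof}
(i) By Lemma \ref{lem:exist} all tensor powers of $X_j$ have a half-braiding with $\D_i$. By Lemma \ref{lem:unique} these restrict to direct summands, so that every object of $\D_j$ has one. The same lemma gives uniqueness and naturality in $W$.

One hexagon identity is the definition of a half-braiding. The other one reads
\begin{equation}
c^{ji}_{W\otimes W',U}=(c^{ji}_{W,U}\otimes\id_{W'})\circ(\id_W\otimes c^{ji}_{W',U}).
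\end{equation}
It holds by uniqueness, as both sides are half-braidings on $W\otimes W'$. Together with naturality in $W$, it says that for fixed $U$ the inverses $(c^{ji}_{W,U})^{-1}$ form a half-braiding on $U$ with $\D_j$. Uniqueness, with the roles of $i$ and $j$ exchanged, now gives \eqref{eq:inverse}.

(ii) An object of $\F$ lies in every $\D_j$, and it has only one half-braiding with $\D_i$. So the restriction does not depend on $j$. The remaining statements are special cases of (i).
\end{proof}

\begin{prop}\label{prop:obstruction}
If $n\ge3$ and $K_n$ has a categorification over $R$, then $5=0$ in $R$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:commute}(ii),
\begin{equation}
b^1=(b^2)^\rev=b^3=(b^1)^\rev .
\end{equation}
So $b^1$ is a symmetric braiding of $\F$, and Lemma \ref{lem:five} applies.
\end{proof}

\section{Categorification in characteristic five}\label{sec:five}

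\subsection{The fusion category of type \texorpdfstring{$E_8$}{E8}}\label{sec:E8}

We recall the facts about complex fusion categories that we need.

Let $\B$ be the modular category of $\mathfrak{sl}_2$ at level $28$, with simple objects $V_0,\dots,V_{28}$. It is the semisimple quotient of the idempotent-completed Temperley--Lieb category (see \cite[Ch.\,XII]{Tu}). Thus there are morphisms $\cupp\colon1\to V_1\otimes V_1$ and $\capp\colon V_1\otimes V_1\to1$ that satisfy the snake identities, and there is a primitive $120$th root of unity $a$, such that
\begin{equation}\label{eq:kauffman}
\capp\circ\cupp=\delta:=-a^2-a^{-2}\qquad\text{and}\qquad
c_{V_1,V_1}=a\,\id+a^{-1}\,\cupp\circ\capp .
\end{equation}
The object $V_m$ is the image of the Jones--Wenzl idempotent $f_m\in\End(V_1^{\otimes m})$. We put $q:=a^2$ and $[m]:=(q^m-q^{-m})/(q-q^{-1})$.

By \cite[Sect.\,6]{KO}, the object $A=V_0\oplus V_{10}\oplus V_{18}\oplus V_{28}$ is a connected commutative separable algebra in $\B$ with trivial twist. Its modules form a pivotal fusion category $\M$ with eight simple objects. The tensor product with the free module $Z:=V_1\otimes A$ is described by the graph
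\begin{equation}\label{eq:graph}
\begin{array}{ccccccccccccc}
&&&&&&&&P&&&&\\
&&&&&&&&|&&&&\\
1&\text{---}&Z_1&\text{---}&Z_2&\text{---}&Z_3&\text{---}&Z_4&\text{---}&Q&\text{---}&\tau
\end{array}
\end{equation}
in which $Z_m=V_m\otimes A$. The local modules form a Fibonacci category $\F$ with simple objects $1$ and $\tau$. It is the modular category of $G_2$ at level one, and the twist of $\tau$ is a fifth root of unity. In particular, the double braiding of $\tau$ with itself has fifth roots of unity as eigenvalues.

By \cite[Cor.\,3.30]{DMNO} there is a braided equivalence
\begin{equation}\label{eq:center}
\B\boxtimes\F^\rev\simeq\ZZ(\M),
\end{equation}
under which the forgetful functor restricts to the free module functor on $\B$ and to the inclusion on $\F$. Hence $\F\subset\M$ has a central structure, and $Z$ and $\tau$ carry half-braidings $e^Z$ and $e^\tau$ with $\M$. The component $e^Z_Z$ is the crossing \eqref{eq:kauffman}. Since the two factors in \eqref{eq:center} centralize each other,
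\begin{equation}\label{eq:centralize}
e^\tau_Z=\big(e^Z_\tau\big)^{-1}.
\end{equation}

From \eqref{eq:graph} one reads off
\begin{equation}
Z_2\otimes\tau\cong Z_4\qquad\text{and}\qquad Z_2\otimes Z_2\cong1\oplus Z_2\oplus Z_4 .
\end{equation}
So the even part of $\M$, with simple objects $1,\tau,Z_2,Z_4$, is a categorification of $K_1$ in which $x_1$ labels $Z_2$.

The category $\M$ is graded by parity. Changing the sign of the pivotal structure on the odd part if necessary, we may assume that $Z$ is symmetrically self-dual, of dimension $\delta$. Morphisms between tensor powers of $Z$ can then be drawn as unoriented planar diagrams, whose values are invariant under isotopy. The dimensions of the simple objects are
\begin{equation}\label{eq:dims}
d_{Z_m}=(-1)^m[m{+}1],\qquad d_P=\frac{[5]}{\delta},\qquad d_\tau=\frac{[5]}{[3]},\qquad d_Q=\delta\,d_\tau .
\end{equation}
For $m=1,\dots,5$ the root of unity $q^{2m}$ has order $30,15,10,15,6$, respectively. None of these is a prime power, so $1-q^{2m}$ is a unit of $\mathbb Z[a]$. Therefore $[1],\dots,[5]$, the number $\delta=-[2]$ and all the dimensions \eqref{eq:dims} are units of $\mathbb Z[a]$.

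\subsection{An integral form}

Let $\OO\subset\mathbb C$ be the localization of $\mathbb Z[a]$ at a maximal ideal. Denote by $\TL_\OO$ the $\OO$-linear span of the Temperley--Lieb diagrams, regarded as morphisms between tensor powers of $Z$. It contains the crossing and its inverse. By Wenzl's recursion it also contains $f_1,\dots,f_5$.

The image of $f_5$ in $\M$ is $P\oplus Q$, and $P$ occurs exactly once in $Z^{\otimes5}$. Let $p\in\End(Z^{\otimes5})$ be the idempotent with image $P$.

\begin{defi}
We denote by $\Lambda$ the smallest $\OO$-linear monoidal subcategory of $\M$ that has the objects $Z^{\otimes m}$, $m\ge0$, and contains the morphisms $\cupp$, $\capp$ and $p$.
\end{defi}

The following statement is proved in Appendix \ref{app}.

\begin{lem}\label{lem:closed}
We have $\End_\Lambda(1)=\OO$.
\end{lem}

Let $\M_\OO$ be obtained from $\Lambda$ by adjoining direct sums and images of idempotents. This is a rigid monoidal category with a faithful monoidal functor to $\M$.

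\begin{lem}\label{lem:form}
The category $\M_\OO$ is a categorification over $\OO$ of the Grothendieck ring of $\M$.
\end{lem}

\begin{proof}
We first realize the graph \eqref{eq:graph} in $\M_\OO$. Define $Z_m$ for $m\le4$ as the image of $f_m$, define $P$ as the image of $p$, and define $Q$ as the image of $f_5-p$. Wenzl's recursion, which only requires division by $[1],\dots,[5]$, gives isomorphisms
\begin{equation}
Z_m\otimes Z\cong Z_{m-1}\oplus Z_{m+1}\quad(1\le m\le3),\qquad Z_4\otimes Z\cong Z_3\oplus P\oplus Q
\end{equation}
in $\M_\OO$.

For the other vertices we use the following remark. Suppose that $M,N\in\M_\OO$ become simple in $\M$, and that $N$ is a direct summand of $M\otimes Z$ in $\M_\OO$. Bending the $Z$-strand of the projection and of the inclusion gives morphisms $M\to N\otimes Z\to M$ in $\M_\OO$. Their composite is the partial trace of the idempotent with image $N$, and so equals $(d_N/d_M)\,\id_M$. As $d_N/d_M$ is a unit, $M$ is a direct summand of $N\otimes Z$ in $\M_\OO$.

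Hence $Z_4$ is a summand of $P\otimes Z$ and of $Q\otimes Z$. In the first case the complement becomes zero in $\M$, and thus is zero by faithfulness. In the second case the complement becomes $\tau$, and we take it as the definition of $\tau\in\M_\OO$. The same argument then gives $\tau\otimes Z\cong Q$. It follows by induction that every tensor power of $Z$ is a direct sum of copies of the eight objects.

There are no non-zero morphisms between two different ones of these objects, since there are none in $\M$. An endomorphism of one of them, say $M$, has the form $\lambda\,\id_M$ with $\lambda\in\mathbb C$. Its trace $\lambda\,d_M$ lies in $\OO$ by Lemma \ref{lem:closed}, so $\lambda\in\OO$. Finally, finitely generated projective modules over the local ring $\OO$ are free. So every direct summand of a sum of the eight objects is again such a sum, and this covers all objects of $\M_\OO$. The multiplicities in tensor products can be computed in $\M$.
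\end{proof}

\begin{prop}\label{prop:E}
Let $\ko$ be a field that admits a homomorphism $\mathbb Z[a]\to\ko$. Then $K_1$ has a pivotal categorification $\E$ over $\ko$ whose Fibonacci subcategory has a central structure. If $\ko$ has characteristic five, the resulting braiding of the Fibonacci subcategory is symmetric.
\end{prop}

\begin{proof}
Choose $\OO$ such that the homomorphism extends to $\OO$. We claim that the central structure of $\F\subset\M$ is defined over $\OO$.

The isomorphism $e^Z_{Z^{\otimes6}}$ is a product of crossings, so it is invertible in $\TL_\OO$. The object $\tau$ is a summand of $Z^{\otimes6}$ in $\M_\OO$. By naturality, $e^Z_\tau$ is therefore an isomorphism in $\M_\OO$, and by \eqref{eq:centralize} so is $e^\tau_Z$. Multiplicativity and naturality then show that $e^\tau_M$ is an isomorphism in $\M_\OO$ for every $M\in\M_\OO$. The identities required of a central structure hold in $\M_\OO$ because they hold in $\M$. This proves the claim.

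Let $\E$ be obtained from the even part of $\M_\OO$ by extension of scalars to $\ko$. It inherits the central structure, as well as the pivotal structure given by planar diagrams. The double braiding acts on the two summands of $\tau\otimes\tau$ by the images in $\ko$ of fifth roots of unity. In characteristic five these are equal to $1$.
\end{proof}

The hypothesis holds for every algebraically closed field. It also holds for the field $\mathbb F_{25}$. Indeed, $\mathbb F_{25}$ contains a primitive $24$th root of unity, and modulo five this is a root of the $120$th cyclotomic polynomial.

\subsection{Gluing along the Fibonacci subcategory}

Let $\E_1,\dots,\E_n$ be categorifications of $K_1$ over a field $\ko$, with central structures on their Fibonacci subcategories $\F_1,\dots,\F_n$. Put
\begin{equation}
\PP:=\E_1\boxtimes\cdots\boxtimes\E_n\qquad\text{and}\qquad\G:=\F_1\boxtimes\cdots\boxtimes\F_n .
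\end{equation}
Then $\G\subset\PP$ has a central structure and is thereby braided.

\begin{lem}\label{lem:glue}
Let $\F$ be a Fibonacci category over $\ko$. Assume that there is a braided linear functor $\G\to\ZZ(\F)$ whose composite $T\colon\G\to\F$ with the forgetful functor restricts to an equivalence on each $\F_i$. Then $K_n$ has a categorification $\D$ over $\ko$, and there is an essentially surjective linear monoidal functor $\Phi\colon\PP\to\D$.
\end{lem}

\begin{proof}
Since $\G$ is split semisimple with finitely many simple objects, $T$ has a right adjoint $T^{\mathrm r}$. The object $\Omega:=T^{\mathrm r}(1)$ is an algebra in $\G$. It is commutative because $T$ lifts to a braided functor to the center; this is a formal consequence of the adjunction, valid over any field (see \cite[Lemma\,3.5]{DMNO}). By rigidity the monad $T^{\mathrm r}\circ T$ is isomorphic to $-\otimes\Omega$. Hence
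\begin{equation}\label{eq:kleisli}
\Hom_\Omega(U\otimes\Omega,V\otimes\Omega)\cong\Hom_\G\big(U,T^{\mathrm r}T(V)\big)\cong\Hom_\F\big(T(U),T(V)\big)
\end{equation}
for $U,V\in\G$, compatibly with composition. As $T$ is essentially surjective, the category of free $\Omega$-modules in $\G$ is equivalent to $\F$.

Through the central structure, $\Omega$ is a commutative algebra in $\ZZ(\PP)$. Let $\D$ be the category of free right $\Omega$-modules in $\PP$. It is monoidal under $\otimes_\Omega$, and the functor $\Phi:=-\otimes\Omega$ is monoidal and essentially surjective. In particular $\D$ is rigid.

For $I\subseteq\{1,\dots,n\}$ let $X_I\in\PP$ be the simple object whose $i$th factor is labeled by $x_1$ if $i\in I$ and by $1$ otherwise. The functor $X_I\otimes-\colon\G\to\PP$ sends different simple objects to different simple objects, and
\begin{equation}
\PP=\bigoplus_I X_I\otimes\G
\end{equation}
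as a right $\G$-module category. By \eqref{eq:kleisli}, $\D$ is therefore a direct sum of $2^n$ copies of $\F$ as a linear category. So it is split semisimple, with simple objects $\Phi(X_I)$ and $\Phi(X_I)\otimes\tau$, where $\tau$ is the common image of the objects $\tau\in\F_i$. As $\Phi$ is monoidal, these objects obey the fusion rules \eqref{eq:Kn}.
\end{proof}

The algebra $\Omega$ is not required to be separable. Semisimplicity of $\D$ comes instead from the freeness of $\PP$ over $\G$. This is what allows us to use the lemma in characteristic five, where $\F$ has global dimension zero.

\subsection{Fusion categories without a lift}

\begin{thm}\label{thm:main}
Let $n\ge1$.
\\[2pt]
(i) The ring $K_n$ has a categorification over $\mathbb F_{25}$.
\\[2pt]
(ii) If $n\ge3$ and $K_n$ has a categorification over a commutative ring $R$, then $5=0$ in $R$.
\\[2pt]
(iii) The ring $K_n$ is the Grothendieck ring of a fusion category over an algebraically closed field $\ko$ if and only if $n\le2$ or $\ko$ has characteristic five.
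\end{thm}

\begin{proof}
(i) Let $\E$ be the category of Proposition \ref{prop:E} over $\mathbb F_{25}$, with Fibonacci subcategory $\F$, and take $\E_i=\E$ for all $i$. Since $\F$ is symmetric, the tensor product $\F^{\boxtimes n}\to\F$ is a braided functor. Compose it with the braided functor $\F\to\ZZ(\F)$ and apply Lemma \ref{lem:glue}.

(ii) This is Proposition \ref{prop:obstruction}.

(iii) In view of (i) and (ii), it remains to categorify $K_1$ and $K_2$ over an arbitrary algebraically closed field. For $K_1$ this is Proposition \ref{prop:E}. For $K_2$ take $\E_1=\E$, and let $\E_2$ be $\E$ with the opposite tensor product. Then $\ZZ(\E_2)\simeq\ZZ(\E)^\rev$, so that $\G\simeq\F\boxtimes\F^\rev$. Now Lemma \ref{lem:glue} applies to the canonical braided functor $\F\boxtimes\F^\rev\to\ZZ(\F)$.
\end{proof}

Denote by $\D^{(n)}$ the category constructed in part (i), with scalars extended to an algebraically closed field of characteristic five. A lift has the same fusion rules as the category that it lifts. So part (ii) gives

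\begin{cor}\label{cor:nolift}
For $n\ge3$ the fusion category $\D^{(n)}$ has no lift to any commutative ring in which $5\ne0$. In particular, the fusion category $\D^{(3)}$, of rank $16$, does not lift to characteristic zero.
\end{cor}

In terms of $6j$-symbols the result reads as follows. Consider the commutative ring generated over $\mathbb Z$ by the $6j$-symbols for the fusion rules $K_3$, subject to the equations and invertibility conditions recalled after Definition \ref{def:cat}. This ring is non-zero, and it is annihilated by $5$.

The failure to lift has nothing to do with a defect of the duality:

\begin{prop}\label{prop:spherical}
The fusion category $\D^{(n)}$ is spherical, with $\dim(\tau)=3$ and $\dim(X_i)=2$.
\end{prop}

\begin{proof}
The pivotal structure of $\PP=\E^{\boxtimes n}$ provides isomorphisms $\Phi(M)\to\Phi(M)^{**}$, for $M\in\PP$, that are compatible with tensor products. We must show that they are natural with respect to all morphisms of $\D^{(n)}$. The morphisms for which naturality holds are closed under linear combinations, composition and tensor product, and they include all morphisms that come from $\PP$.

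They also include the isomorphisms between the $n$ objects $\Phi(\tau)$, for $\tau\in\F_i$. Indeed, $\Phi$ identifies each $\F_i$ with the Fibonacci subcategory of $\D^{(n)}$. That subcategory has only one pivotal structure, since its identity functor has no non-trivial monoidal automorphism.

By means of these two kinds of morphisms, every object $\Phi(M)$ can be decomposed into the simple objects $\Phi(X_I)$ and $\Phi(X_I\otimes\tau)$ with $\tau\in\F_1$. So they generate all morphisms, and $\D^{(n)}$ is pivotal. It is spherical because all simple objects are self-dual.

Finally, $3$ is the only solution of $d^2=1+d$ in characteristic five. The image of $q^2$ has order six, so $\dim(X_i)=q^2+1+q^{-2}=2$.
\end{proof}

\begin{rem}
(i) The global dimension of $\D^{(n)}$ is $(1+3^2)(1+2^2)^n=0$. For $n\ge3$ it has to vanish, by the lifting theorem \cite[Thm.\,9.3]{ENO}.
\\[2pt]
(ii) The category $\E^{\boxtimes3}$ lifts to characteristic zero by Lemma \ref{lem:form}, and $\Phi\colon\E^{\boxtimes3}\to\D^{(3)}$ is surjective. So the class of liftable fusion categories is not closed under quotients. The smaller class of fusion categories of non-zero global dimension is closed under quotients, by \cite{Et}.
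\\[2pt]
(iii) Theorem \ref{thm:main}(ii) applies equally to every fusion ring that contains $K_3$ as a based subring. Hence no fusion category that contains $\D^{(3)}$ as a fusion subcategory lifts to characteristic zero.
\end{rem}

\appendix

\section{Evaluation of closed diagrams}\label{app}

In this appendix we prove Lemma \ref{lem:closed}. The method follows \cite{Bi} and \cite{BMPS}: boxes are pulled to the outside of a diagram and then merged in pairs. We use the idempotent $p$ as the generator, rather than a vector annihilated by all caps. This keeps every coefficient in $\OO$.

Let $\widehat p\in\Hom(1,Z^{\otimes10})$ be the composite of five nested cups with $p\otimes\id_{Z^{\otimes5}}$. We draw it as a box with ten legs. For $1\le k\le9$ let $\capp_k\colon Z^{\otimes10}\to Z^{\otimes8}$ be the morphism that joins the legs $k$ and $k+1$. Let $\rho$ be the rotation by one leg,
\begin{equation}
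\rho(u):=(\id_{Z^{\otimes10}}\otimes\capp)\circ(\id_Z\otimes u\otimes\id_Z)\circ\cupp
\qquad\text{for }u\in\Hom(1,Z^{\otimes10}).
\end{equation}
Naturality of the half-braiding $e^Z$ says that a strand can be passed over any box:
\begin{equation}\label{eq:pass}
\id_Z\otimes u=\big(e^Z_{Z^{\otimes10}}\big)^{-1}\circ(u\otimes\id_Z).
\end{equation}
Here $(e^Z_{Z^{\otimes10}})^{-1}$ is a product of ten inverse crossings, and so belongs to $\TL_\OO$.

\begin{lem}\label{lem:rot}
(i) We have $\capp_k\circ\widehat p\in\TL_\OO$ for $1\le k\le9$.
\\[2pt]
(ii) There is a unit $\omega\in\OO$ such that $\rho^m(\widehat p)-\omega^m\,\widehat p\in\TL_\OO$ for all $m\ge0$.
\end{lem}

\begin{proof}
(i) For $k\ne5$ the composite vanishes, because $P$ does not occur in $Z^{\otimes3}$. For $k=5$ it is obtained by bending the legs of the right partial trace of $p$. The idempotent $p$ is dominated by $f_4\otimes\id_Z$, and the image $Z_4$ of $f_4$ is simple. So this partial trace is $(d_P/d_{Z_4})\,f_4=\delta^{-1}f_4$, which lies in $\TL_\OO$.

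(ii) Insert \eqref{eq:pass} into the definition of $\rho(u)$. One of the ten crossings forms a curl with the cup and the cap, and by \eqref{eq:kauffman} the curl contributes a factor $-a^{\pm3}$. What remains is the braid that carries the last leg of $u$ across the other nine, applied to $u$. Expand these nine crossings by \eqref{eq:kauffman}. One term is $a^{\pm9}$ times the identity. Each of the other terms factors through some $\capp_k$. Thus
\begin{equation}
\rho(u)=\omega\,u+\sum_{k=1}^9t_k\circ\capp_k\circ u ,
\end{equation}
where $-\omega$ is a power of $a$ and $t_k\in\TL_\OO$. For $u=\widehat p$ the sum lies in $\TL_\OO$ by (i). As $\rho$ permutes the Temperley--Lieb diagrams, the claim follows by induction on $m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:closed}]
Consider the $\OO$-span of the morphisms
\begin{equation}
t\circ\big(\widehat p^{\,\otimes N}\otimes\id_{Z^{\otimes m}}\big)\qquad\text{with }t\in\TL_\OO\text{ and }N,m\ge0 .
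\end{equation}
It contains $\cupp$, $\capp$ and $p$, and it is closed under composition. By \eqref{eq:pass} it is also closed under tensor products. So it contains all morphisms of $\Lambda$. The same use of \eqref{eq:pass} expresses any closed planar diagram with $N$ boxes as an $\OO$-linear combination of diagrams $t\circ\widehat p^{\,\otimes N}$, with the same $N$, where $t$ is a non-crossing pairing of the $10N$ legs.

We show by induction on $N$ that closed diagrams with $N$ boxes have values in $\OO$. For $N=0$ the value is a power of $\delta$. Let $N\ge1$, and consider a diagram $t\circ\widehat p^{\,\otimes N}$ as above.

Suppose first that $t$ joins two legs of the same box. As $t$ is non-crossing, it then joins two neighbouring legs of that box. By Lemma \ref{lem:rot}(i) the diagram is an $\OO$-linear combination of diagrams with $N-1$ boxes.

Otherwise $N\ge2$. Form the simple graph whose vertices are the boxes, with an edge between two boxes if some strand joins them. The boxes lie on a line and all strands lie on one side of it, so this graph is outerplanar. It therefore has a vertex of degree at most two. The corresponding box has ten legs, so it is joined to some other box by at least five strands. These strands are consecutive at both boxes, because $t$ is non-crossing and joins no box to itself.

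Take a disk that contains the two boxes and five consecutive ones of these strands. Inside the disk we see the composite, in $\End(Z^{\otimes5})$, of two rotations of $p$. By Lemma \ref{lem:rot}(ii) this composite is a unit times $p\circ p=p$, plus an $\OO$-linear combination of diagrams with at most one box. So again the closed diagram is an $\OO$-linear combination of closed diagrams with fewer than $N$ boxes. This completes the induction.
\end{proof}

\end{document}
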